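\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\del}{\delta}
\newcommand{\Del}{\Delta}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\hm}{h_{\max}}

\begin{document}

\title[Entropy high in the cusp]{Sharp entropy asymptotics high in the cusp for diagonal flows on the space of lattices}
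\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every diagonal flow on the space of unimodular lattices in $\bR^d$, $d\geq3$, we construct ergodic measures supported on lattices with a vector of length at most $\del$, whose entropy exceeds the critical value for escape of mass by an explicit multiple of $\del^d$. If $d\geq5$ and no eigenvalue has multiplicity $d-1$, we prove that the exponent and the constant are both optimal. This extends and sharpens theorems of Kadyrov and Kim on flows with two eigenvalues.
\end{abstract}
\maketitle

\section{Introduction}
Let $d\geq3$ and let $X=\SL_d(\bR)/\SL_d(\bZ)$ be the space of unimodular lattices in $\bR^d$. Up to the order of the coordinates and the unit of time, a nontrivial diagonal flow on $X$ has the form
\[
a_t=\operatorname{diag}(e^{w_1t},\dots,e^{w_dt}),\qquad w_1\geq\dots\geq w_d,\quad \sum_iw_i=0,\quad\sum_{w_i>0}w_i=1.
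\]
The maximal entropy of $a=a_1$ is $\hm=\sum_{i<j}(w_i-w_j)$. If $a$ has two eigenvalues, of multiplicities $m$ and $n$, then the $w_i$ are $1/m$ and $-1/n$, and $\hm=m+n$.

\begin{thm}\cite{Kad12,Kim24}\label{Thm_Kim}
If $a$ has two eigenvalues, then there are $a$-invariant probability measures $\mu_k$ on $X$ which tend to the zero measure and satisfy $h_{\mu_k}(a)\to\hm-1$.
\end{thm}

Kadyrov treated the case $\min(m,n)=1$, and Kim obtained the other cases from the variational principle of \cite{DFSU24}. The limit $\hm-1$ cannot be raised. This is due to \cite{KKLM17} for two eigenvalues and to Mor \cite{Mor23,Mor25} for general flows. Mor also announced that his bound is attained. For rank one analogues see \cite{ELMV12,KP17}.

These results do not say how much entropy is available at a given height in the cusp. Let $\lam_i(x)$ be the successive minima of $x$ for the supremum norm $\|\cdot\|$, and put
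\[
X(\del)=\{x\in X:\lam_1(x)\leq\del\},\qquad h(\del)=\sup_\mu h_\mu(a),
\]
where $\mu$ runs over the $(a_t)$-invariant probability measures on $X(\del)$. For two eigenvalues, Kim's construction gives $h(\del)\geq\hm-1-o(1)$. Rates have been studied for $\min(m,n)=1$, in terms of the dimension of Dirichlet improvable vectors. There Cheung and Chevallier \cite{CC16} placed the excess over the limiting dimension between $\del^{d+o(1)}$ and $O(\del^{d/2})$, and the exponent is the subject of a recent preprint of Yang and Zhu \cite{YZ26}.

In this article we find the next term of $h(\del)$, allowing any number of eigenvalues, including the eigenvalue $1$. To describe its coefficient, write $\bR^d=E_+\oplus E_0\oplus E_-$ and $v=(p,z,q)$ according to the signs of the $w_i$, and let $d_\pm=\dim E_\pm$. For $q\in E_-\smallsetminus\{0\}$, define $\tau(q)$ by $\|a_{\tau(q)}q\|=1$.

\begin{defi}\label{Def_c}
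Let $v=(p,z,0)\neq0$ and $v'=(0,z',q)$, with $\|z\|,\|z'\|\leq1$ and $q\neq0$. A \textit{bridge} from $v$ to $v'$ is a lattice $\Del$ of rank two which contains $v$ and $v'$ as primitive vectors and satisfies $\lam_1(a_t\Del)\leq1$ for all $t\in\bR$. Put
\[
W(v,v')=\sum_{\text{bridges }\Del}[\Del:\bZ v+\bZ v']^{-d},\qquad
K(z,z')=\iint_{0\leq\tau(q)\leq1}W(v,v')\,dp\,dq,
\]
with $W=0$ for all other pairs. Let $\varrho(a)$ be the spectral radius of the kernel $K$ on $L^2(E_0)$, and set
\[
c(a)=\frac{\varrho(a)}{2\zeta(d-1)}.
\]
If $E_0=0$, then $\varrho(a)$ is just the number $K$. For $d\leq4$, where $K$ may be infinite, we use only bridges of index at most $N_0$ and let $N_0\to\infty$.
\end{defi}

We will see that, with $D=d-\min(d_+,d_-)$,
\begin{equation}\label{Eq_cbounds}
\frac{2^{d-1}}{\zeta(d-1)}\leq c(a)\leq\frac{2^{d-1}}{\zeta(d-1)}\cdot\frac{\zeta(D-1)}{\zeta(D)}.
\end{equation}
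In particular, $c(a)$ is finite when $d\geq5$.

\begin{thm}\label{Thm_main}
Let $(a_t)$ be any flow as above.
\begin{enumerate}
\item For all small $\del$, there is an ergodic $(a_t)$-invariant probability measure $\mu_\del$, with compact support contained in $X(\del)$, such that
\[
\liminf_{\del\to0}\del^{-d}\big(h_{\mu_\del}(a)-(\hm-1)\big)\geq c(a).
\]
\item If $d\geq5$ and no eigenvalue of $a$ has multiplicity $d-1$, then
\[
h(\del)=\hm-1+(c(a)+o(1))\,\del^d\qquad\text{as }\del\to0.
\]
\end{enumerate}
\end{thm}

By Mahler's criterion, $\mu_\del$ tends to the zero measure. For the flows of Theorem \ref{Thm_Kim} the coefficient has a closed form.

\begin{cor}\label{Cor_main}
Suppose that $a$ has two eigenvalues, of multiplicities $m,n\geq2$, and let $D=\max(m,n)$. If $D\geq3$, then
\[
h(\del)=m+n-1+\left(\frac{2^{m+n-1}\zeta(D-1)}{\zeta(m+n-1)\zeta(D)}+o(1)\right)\del^{m+n}.
\]
If $m=n=2$, then $\del^{-4}(h(\del)-3)\to\infty$.
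\end{cor}

Thus the order $\del^d$ can fail when $d=4$. We do not prove matching upper bounds for $d\leq4$, or for Kadyrov's flows, which are those with an eigenvalue of multiplicity $d-1$.

The proof is a renewal argument. A vector stays short for time $t$ with probability about $e^{-t}$, and it is then replaced by another one, across a bridge, with probability about $\del^d$. Most of the work goes into showing that all other ways of staying in $X(\del)$ are negligible. For this we use systems of inequalities in the manner of \cite{EMM98}, with exponents close to those of \cite{KKLM17}. Products of covolumes along flags play the role of the linear functionals of \cite{Mor25}. The idea of grouping consecutive short vectors that lie in one plane comes from \cite{Che11,CC16}.

\textit{Structure of the paper.}
In Section \ref{Sec2}, we replace the flow by a random walk and estimate moments of covolumes. Section \ref{Sec3} counts the possible successors of a short vector. In Sections \ref{Sec4} and \ref{Sec5}, we bound the probability of staying in $X(\del)$ from below and from above. Section \ref{Sec6} converts these bounds into Theorem \ref{Thm_main} and Corollary \ref{Cor_main}.

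\section{Moment estimates using a random walk}\label{Sec2}
In this section, we set up the walk and prove three estimates used throughout.

Reversing time does not change $h(\del)$. It replaces $K$ by its transpose, because $W\,dp\,dq$ is invariant under the flow and $\{0\leq\tau(q)\leq1\}$ is a fundamental domain for $a$. So we may, and will, assume that
\begin{equation}\label{Eq_standing}
w_2>w_d,\qquad\text{or equivalently}\qquad w_1<(d-1)|w_d|.
\end{equation}
From now on, $m$ is a fixed index with $w_m\geq0\geq w_{m+1}$, and $n=d-m$. Let $E_*$ be the eigenspace for $w_d$ and $E^*$ the sum of the other eigenspaces, and write $y=(y^*,y_*)$ accordingly. Let $U$ be the expanding horospherical subgroup of $a$. It contains the group $U_0$ of maps $(y^*,y_*)\mapsto(y^*+Ay_*,y_*)$.

Fix a large integer $M$. The walk is indexed by $t\in\frac1M\bZ_{\geq0}$ and is defined by
\[
x_{t+1/M}=a_{1/M}u_tb_tx_t.
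\]
Here all $u_t\in U$ and $b_t\in U_0$ are independent, with fixed continuous compactly supported densities on $U$ and on $U_0$. We have $x_{t+s}=a_su_{t,s}x_t$ with $u_{t,s}\in U$, and $u_{t,s}$ converges to some $u_{t,\infty}$ as $s\to\infty$. For $s>0$ the law of $u_{t,s}$ is a convolution with that of $u_t$, so it has a continuous density, bounded uniformly in $s$. We take the supports so small that all $u_{t,s}^{\pm1}$ are within $1/(10M)$ of the identity in operator norm. The walk then shadows the \textit{true orbit}
\[
\hat x_t=u_{t,\infty}x_t=a_t\hat x_0.
\]
We follow lattice vectors and subspaces along the walk, and write $v_t,V_t$ for their positions in $x_t$, and $\hat v_t$ for the position in $\hat x_t$. The Euclidean covolume of a rational subspace $V$ is denoted by $|V|$, and the Euclidean norm of $v$ by $|v|$.

For small $\del$, put
\[
L=\lceil\log(1/\del)\rceil,\quad T=L^4,\quad\gamma=L^{-5},\quad f(v)=(\del/\|v\|)^m,\quad g(v)=f(v)^{1-\gamma}.
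\]
Implied constants, and the positive constants $C$ and $\kappa$, may depend on the flow, the walk and other fixed parameters, but not on $\del$. We write $A\lesssim B$ for $A\ll L^CB$.

For $\bs\in\bR^{d-1}$, let $\nu_j=j+\sum_{k\geq j}s_k$ for $1\leq j\leq d$, and define
\[
\chi(\bs)=\min_{w'}\sum_j\nu_jw'_j-\sum_jjw_j,
\]
where $w'$ runs over the rearrangements of $w$. The function $\chi$ is concave. If $\nu^\uparrow$ is the increasing rearrangement of $\nu$, then $\chi(\bs)=\sum_je_jw_j$, where $e_j=\nu_j^\uparrow-j$. We write $\be_k$ for the standard basis of $\bR^{d-1}$. For example, $\chi(m\be_1)=\chi(n\be_{d-1})=1$.

\begin{lem}\label{Lem_moment}
Let $V_1\subset\dots\subset V_{d-1}$ be a complete rational flag of $x_0$. Uniformly for bounded $\bs$,
\[
\bE\prod_k|V_{k,t}|^{-s_k}\ll(1+t)^Ce^{-\chi(\bs)t}\prod_k|V_k|^{-s_k}.
\]
For a vector $v$, a hyperplane $V$ and $\rho>0$,
\[
\bP(\|v_t\|\leq\rho)\ll\prod_i\min\Big(1,\frac{\rho e^{-w_it}}{\|v\|}\Big),\qquad
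\bP(|V_t|\leq\rho)\ll\prod_i\min\Big(1,\frac{\rho e^{w_it}}{|V|}\Big).
\]
\end{lem}
\begin{proof}
Let $P$ be the parabolic subgroup opposite to $U$. For bounded $y\in P$, the elements $a_tya_{-t}$, $t\geq0$, are bounded. If $y$ is uniform in a bounded open subset of $P$, then $yu_{0,t}$ has a bounded, compactly supported density on $\SL_d(\bR)=P\cdot\SO(d)$. So, up to constants, we may replace $u_{0,t}$ by a Haar random element of $\SO(d)$.

The first expectation, divided by $\prod_k|V_k|^{-s_k}$, then becomes the value at $a_t$ of the spherical function with real parameter $-\nu$. By Harish-Chandra's estimates \cite[Proposition 7.15]{Kna86}, this is at most $\exp(t\max_{w'}\langle-\nu,w'\rangle)\,\Xi(a_t)$, and $\Xi(a_t)\ll(1+t)^C\exp(t\sum_jjw_j)$.

A uniform point of the unit sphere lies in a centred box with sides $R_i$ with probability $\ll\prod_i\min(1,R_i)$. Applied to $\bR^d$ and to its dual, this gives the last two bounds.
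\end{proof}

Keeping the factors with $i\leq m$, and then summing over dyadic scales, we obtain
\begin{equation}\label{Eq_vector}
\bP(\|v_t\|\leq\rho\del)\ll\rho^me^{-t}f(v),\qquad \bE\big[g(v_t);\|v_t\|\leq C\del\big]\lesssim e^{-t}f(v).
\end{equation}
The same bounds hold for hyperplanes, with $n$ in place of $m$.

\begin{lem}\label{Lem_restart}
Let $A_t$ be adapted events, and let $F_t=\prod_k|V_k(t)|^{-s_k}$ for an adapted choice of rational flags of $x_t$. Call $t$ a \emph{restart} unless $t>0$, the event $A_{t-1/M}$ holds, and $V_k(t)$ is the image of $V_k(t-1/M)$ whenever $s_k\neq0$. If $\alpha<\chi(\bs)$, then for every $J$,
\[
\sum_{t\leq J}e^{\alpha t}\bE[F_t;A_t]\ll\big(1+(\chi(\bs)-\alpha)^{-C}\big)\sum_{t\leq J}e^{\alpha t}\bE[F_t;A_t,\ t\text{ is a restart}].
\]
\end{lem}
\begin{proof}
Split according to the last restart $s\leq t$. The event $A_s$ holds, and the flag at time $t$ is the image of the flag at time $s$. Condition on the walk up to time $s$, discard all later conditions, apply Lemma \ref{Lem_moment}, and sum over $t-s$.
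\end{proof}

Let $V_k(x)$ be the span of vectors realizing the first $k$ minima of $x$, so that $|V_k(x)|\asymp\lam_1\cdots\lam_k$. We say that $x$ is \textit{on wall $k$} if $\lam_{k+1}\leq4\lam_k$. One step changes norms by a factor of at most $2$. Hence, if $x_t$ is not on wall $k$, then $V_k(x_t)$ is the image of $V_k(x_{t-1/M})$.

For a primitive vector $v\in x$, define
\[
H_k(x,v)=\max_{V\ni v,\ \dim V=k}\frac{|v|^{(d-k)/(d-1)}}{|V|},\qquad H(x,v)=\max_{1\leq k\leq d}H_k(x,v).
\]
Thus $1/H_k$ is the least covolume of a sublattice of rank $k-1$ in $x/\bZ v$, after this quotient is rescaled to be unimodular. In particular $H_1=H_d=1$, and before rescaling,
\begin{equation}\label{Eq_crude}
\#\{y\in x/\bZ v:0<|y|\leq\rho\}\ll H^{d-1}|v|\rho^{d-1}.
\end{equation}

\begin{lem}\label{Lem_quotient}
Fix $0<\sigma<d-1$. Let $v\in x_0$ be primitive and let $A_t$ be decreasing adapted events. Then
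\[
e^t\bE[g(v_t)H(x_t,v_t)^\sigma;A_t]\lesssim e^{-\gamma t/2}g(v)H(x_0,v)^\sigma+\sum_{s\leq t}e^{-\gamma(t-s)/2}e^s\bE[g(v_s);A_s].
\]
\end{lem}
\begin{proof}
Let $2\leq k\leq d-1$, and let $\bs$ be the exponents of $gH_k^\sigma$ as a function of the flag $\bR v\subset V$. Up to adding a constant to all entries, $\nu$ is obtained by subtracting $\gamma m$ from the first entry of
\[
\Big(1-\frac\sigma{d-1}\Big)(m+1,2,\dots,d)+\frac\sigma{d-1}(m+1,d-k+2,\dots,d,2,\dots,d-k+1).
\]
Each of these two vectors alone gives $\chi=1$. A rearrangement $w'$ which is minimizing for both must satisfy $w'_2=\dots=w'_d$. By \eqref{Eq_standing} this forces $w_1'=-1$, and then $w'$ gives the value $1+\gamma m$. Every other $w'$ gives at least $1+\kappa-O(\gamma)$. Hence $\chi(\bs)\geq1+\gamma$.

Put $Y_k=\sum_{s\leq t}e^{(1+\gamma/2)s}\bE[gH_k^\sigma;A_s]$ and $Y=Y_1+g(v)H(x_0,v)^\sigma$. The span of the first $k-1$ minima of $x_s/\bZ v_s$ can change only when the $(k-1)$th and $k$th minima are comparable. In that case $H_k^2\asymp H_{k-1}H_{k+1}$. So Lemma \ref{Lem_restart} and the Cauchy--Schwarz inequality give $Y_k\lesssim\sqrt{Y_{k-1}Y_{k+1}}+Y$.

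With $Y'=Y+\max_kY_k$, induction on $k$ gives $Y_k/Y'\lesssim(Y/Y')^{2^{-k}}$. Therefore $Y'\lesssim Y$. Keeping only the term $s=t$ of each $Y_k$ proves the lemma.
\end{proof}

\section{Counting the next short vector}\label{Sec3}
In this section, we first prove \eqref{Eq_cbounds}. We then show that, given a short vector, the other lattice vectors are equidistributed after time $T$.

The lattices of rank two in which $v$ and $v'$ are primitive are
\[
\Del_{r/N}(v,v')=\bZ v+\bZ\,\frac{v'-rv}N,\qquad 0\leq r<N,\quad\gcd(r,N)=1.
\]
The index of $\bZ v+\bZ v'$ in $\Del_{r/N}$ is $N$.

\begin{lem}\label{Lem_bridge}
Let $v,v'$ be as in Definition \ref{Def_c}. If $\Del_{r/N}(v,v')$ is a bridge, then $\|a_{\tau(q)}p\|\leq N$. The converse holds if $N=1$, and also if $a$ has two eigenvalues and $d_+\leq d_-$.
\end{lem}
\begin{proof}
For $t<\tau(q)$ we have $\|a_tv'\|>1$. So a nonzero vector $a_t(iv+jv')/N$ of the lattice with norm at most $1$ has $i\neq0$, which gives $\|a_tp\|\leq N$.

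For the converse, $a_tv'$ is short when $t\geq\tau(q)$. Let $t<\tau(q)$. If $N=1$, then $a_tv$ is short. If $a$ has two eigenvalues and $d_+\leq d_-$, then $\|a_tp\|\|a_tq\|$ is nondecreasing in $t$, hence at most $N$. Minkowski's theorem now gives $\lam_1(a_t\Del_{r/N})^2\leq\|a_tp\|\|a_tq\|/N\leq1$.
\end{proof}

The set $\{(p,q):0\leq\tau(q)\leq1,\ \|a_{\tau(q)}p\|\leq N\}$ has volume $2^{d_++d_-}N^{d_+}$. Hence, for $\|z\|,\|z'\|\leq1$,
\begin{equation}\label{Eq_K}
2^{d_++d_-}\leq K(z,z')\leq2^{d_++d_-}\sum_{N\geq1}\varphi(N)N^{d_+-d},
\end{equation}
where $\varphi$ is Euler's function. By time reversal, $N^{d_+}$ may be replaced by $N^{d_-}$. This proves \eqref{Eq_cbounds}.

Put $T_1=L^{7/2}$. A pair $(x,v)$, with $v\in x$ primitive, is \textit{prepared} if
\[
H(x,v)\leq e^{L^2},\qquad e^{-w_1T-T_1}\leq\|v\|\leq1,\qquad\|q(v)\|\leq e^{-L^5}.
\]
The last condition ensures that $U_0$ hardly moves $v$. For bounded $u\in U$ and $b\in U_0$,
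\begin{equation}\label{Eq_fixed}
\|a_Tubv-a_Tuv\|\ll e^{T-L^5}.
\end{equation}
Every primitive $v'\in x\smallsetminus\bZ v$ can be written uniquely as $Ny+rv$, with $r/N$ as above and with $y\in x$ primitive modulo $v$. We call $r/N$ the \textit{type} of $v'$.

\begin{prop}\label{Prop_count}
Let $(x,v)$ be prepared, let $u$ lie in a fixed bounded subset of $U$, and let $N\leq e^{T_1}$. Let $F,F'\geq0$ be measurable functions on $\bR^d$. Suppose that $F$ is supported in $\{\|y\|\leq e^{T_1},\ \|y_*\|\geq e^{-T_1}\}$, and that
\[
F(y)\leq F'(y+\xi)\qquad\text{for all }y\text{ and all }\xi\in E_*\text{ with }\|\xi\|\leq e^{-2T_1}.
\]
Let $b$ have the law of $b_0$, and put $I(F)=\bE\sum_{v'}F(a_Tubv')$, the sum being over the vectors of type $r/N$. Then, uniformly as $\del\to0$,
\[
I(F)\leq\frac{1+o(1)}{\zeta(d-1)N^d}\int F',\qquad I(F')\geq\frac{1-o(1)}{\zeta(d-1)N^d}\int F.
\]
\end{prop}
\begin{proof}
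Let $R=e^{|w_d|T}$, so that $e^{T_1}=R^{o(1)}$. Consider a cube whose side is $R^{1+o(1)}$ and whose distance from $0$ is at most $R^{1+o(1)}$. We claim that the vectors $y\in x$ which are primitive modulo $v$ have density $(1+o(1))/\zeta(d-1)$ in it.

By \eqref{Eq_standing}, we have $\lam_d(x)\ll H|v|^{-1/(d-1)}\leq R^{1-\kappa}$. So the lattice $\bZ v+kx$ has covolume $k^{d-1}$ and covering radius $O(kR^{1-\kappa})$. For $k\leq R^{\kappa/2}$, its density in the cube is therefore $k^{1-d}(1+O(R^{-\kappa/3}))$, and at most $R^{d-2\kappa+o(1)}$ of its points there lie in $\bZ v$. By \eqref{Eq_crude}, all the larger $k$ together contribute at most $R^{d+o(1)}\sum_{k>R^{\kappa/2}}k^{1-d}$ points outside $\bZ v$. M\"obius inversion proves the claim. Since $N=R^{o(1)}$, the vectors of type $r/N$ have density $(1+o(1))/(\zeta(d-1)N^d)$ in such cubes.

Write $uby=(u'(y^*-Ay_*),y_*)$. Here $u'$ is a fixed bounded unipotent map of $E^*$, and the random matrix $A$ has a continuous compactly supported density. Let $\phi(\cdot,\xi)$ be the density of $A\xi$. The function $\phi$ is continuous for $\xi\neq0$, homogeneous of degree $-\dim E^*$, and vanishes unless its first argument is $O(\|\xi\|)$. With $\tilde F(\xi',\xi)=F(a_T(u'\xi',\xi))$, we have
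\[
\bE F(a_Tuby)=\int_{E^*}\tilde F(\xi',y_*)\,\phi(y^*-\xi',y_*)\,d\xi'.
\]
On the support of $\tilde F$ we have $\|\xi'\|\leq R^{1-\kappa}$ and $Re^{-T_1}\leq\|\xi\|\leq Re^{T_1}$.

Cut $E_*$ into cubes $\Pi$ of side $Re^{-2T_1}$, and put
\[
\Theta=\sum_\Pi\operatorname{vol}(\Pi)\sup_{\xi\in\Pi}\int\tilde F(\xi',\xi)\,d\xi'.
\]
Then $\int F\leq\Theta\leq\int F'$. For each $\Pi$ that contributes, consider
\[
\sum_{y\text{ of type }r/N,\ y_*\in\Pi}\ \sup_{\|\xi'\|\leq R^{1-\kappa}}\phi(y^*-\xi',y_*),
\]
and the same sum with an infimum. By the claim and the uniform continuity of $\phi$ on $\|\xi\|\asymp1$, both are Riemann sums. As $\int\phi(\cdot,\xi)=1$, both equal $(1+o(1))\operatorname{vol}(\Pi)/(\zeta(d-1)N^d)$. So $\Theta/(\zeta(d-1)N^d)$ is, up to a factor $1+o(1)$, an upper bound for $I(F)$ and a lower bound for $I(F')$.
\end{proof}

From now on, a function on $E_+\oplus E_0$ or on $E_0\oplus E_-$ is extended to $\bR^d$ by ignoring the remaining component.

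\section{Construction of orbits that stay in the cusp}\label{Sec4}
In this section, we join long excursions of single vectors by bridges.

\begin{prop}\label{Prop_lower}
Let $0<c<c(a)$. If $M$ is large and $\del$ is then small enough, there are a compact set $\cC\subset X(\del)$ and a starting point $x_0$ such that
\[
\sum_te^{(1-c\del^d)t}\,\bP(x_s\in\cC\text{ for all }s\leq t)=\infty.
\]
\end{prop}
\begin{proof}
Fix $\Lam$ with $2\zeta(d-1)c<\Lam<\varrho(a)$.

\textit{Step 1: test functions.}
For each $r/N$, consider the set of pairs $v=(p,z,0)$, $v'=(0,z',q)$ with
\[
p\neq0,\quad q_*\neq0,\quad\|z\|,\|z'\|<1,\quad0<\tau(q)<1,\quad\sup_t\lam_1(a_t\Del_{r/N}(v,v'))<1.
\]
This set is open, because $v$ or $v'$ is short outside a bounded time interval. The supremum is homogeneous of degree one in $(v,v')$, so it equals $1$ only on a null set.

Choose continuous functions $0\leq\Omega_{r/N}\leq1$ with compact support in these sets, all but finitely many of them zero. Put $K'=\sum N^{-d}\iint\Omega_{r/N}\,dp\,dq$. Such kernels approximate any truncation of $K$ in the Hilbert--Schmidt norm, and the spectral radius is continuous on compact operators. So we can make the spectral radius of $K'$ larger than $\Lam$.

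By the Krein--Rutman theorem, $K'$ has a continuous eigenfunction $\psi_0\geq0$ for its spectral radius. Let $\psi=\psi_0\one_{\{\psi_0\geq\eps'\}}$. Then $\|\psi_0-\psi\|_1=o(\eps')$ as $\eps'\to0$. So, for small $\eps'$, the function $K'\psi-\Lam\psi$ has a positive lower bound on $\{\psi>0\}$. Define
\[
\Phi_1(v)=\sum_{r/N}N^{-d}\int\Omega_{r/N}(v,v')\psi(z')\,dv',\qquad\Phi=\max(\Phi_1-\eps,0).
\]
These are continuous functions on $E_+\oplus E_0$ with compact support in $\{p\neq0\}$. For small $\eps>0$,
\begin{equation}\label{Eq_sub}
\int\Phi(p,z)\,dp\geq\Lam\psi(z).
\end{equation}
None of these choices depends on $M$ or $\del$.

\textit{Step 2: a renewal inequality.}
Let $\cC=\{\exp(-\del^{-3d})\leq\lam_1\leq\del\}$. For an integer $j\geq T$, call a primitive vector $v$ \textit{$j$-good} if $x_t\in\cC$ for all $t\leq j-T$, and if at time $j-T$,
\[
\|v\|\leq\del,\qquad\|q(v)\|\leq e^{-L^5},\qquad H(x,v)\leq\del^{-1}.
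\]
At that time all vectors outside $\bZ v$ are longer than $\del$, so there are at most two $j$-good vectors. Put $Y_j=\sum_{v\ j\text{-good}}\Phi(v_j/\del)$, and $Y_j=0$ for $j<T$. We will show that
\begin{equation}\label{Eq_renewal}
\bE Y_{j'}\geq(1-o(1))\frac{\Lam\del^d}{2\zeta(d-1)}\sum_{L^{10}\leq l\leq\del^{-2d}}e^{-l}\,\bE Y_{j'-l}.
\end{equation}

This implies the proposition. Indeed, choose $v\in E_+\oplus E_0$ with $\Phi(a_Tuv/\del)>0$ for some $u$ in the support of $u_{0,T}$. Choose $x_0$ containing $v$ as a primitive vector, with $H(x_0,v)=1$. Then $\bE Y_T>0$. By \eqref{Eq_renewal}, the sum $\sum_je^{(1-c\del^d)j}\bE Y_j$ is at least $(1-o(1))\Lam/(2\zeta(d-1)c)$ times itself, so it is infinite. Finally, $Y_j$ is bounded, and it vanishes unless the walk stays in $\cC$ up to time $j-T$.

\textit{Step 3: proof of \eqref{Eq_renewal}.}
Let $j=j'-l$ and write $x_j=a_Tubx_{j-T}$, where $b=b_{j-T}$. Condition on the walk up to time $j-T$ and on $u$. Let $v$ be $j$-good and put $v^\circ=a_Tuv_{j-T}$. By \eqref{Eq_fixed}, $\Phi(v_j/\del)\leq\Phi_1(v^\circ/\del)$ for every $b$, and the left side vanishes unless $\Phi_1(v^\circ/\del)\geq\eps/2$. Assume the latter. Then $(x_{j-T},v_{j-T})$ is prepared. Consider
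\[
Z=\sum_{r/N}\ \sum_{v'\text{ of type }r/N}\Omega_{r/N}\big(v^\circ/\del,\,a_{-l}v'_{j'}/\del\big)\,\Phi(v'_{j'}/\del).
\]
Given the later steps of the walk, $a_{-l}v'_{j'}=a_T\tilde ub\,v'_{j-T}$ with a fixed bounded $\tilde u\in U$. The function $\Phi$ does not depend on the $E_*$-component, and $\Omega_{r/N}$ is uniformly continuous. So Proposition \ref{Prop_count} and \eqref{Eq_sub} give
\begin{equation}\label{Eq_Z}
\bE Z\geq(1-o(1))\frac{\Lam\del^de^{-l}}{\zeta(d-1)}\Phi_1(v^\circ/\del).
\end{equation}

Take a nonzero term of $Z$. By compactness there are $T_0,\eps_0>0$ with the following property, for every pair in the support of $\Omega_{r/N}$. The first vector has norm at most $1-\eps_0$ at times $\leq-T_0$, the second one at times $\geq T_0$, and some nonzero vector of $\Del_{r/N}$ at each time in between.

On $[j-T,j']$ the walk is within relative error $1/M$ of the orbit $a_{t-j'}x_{j'}$. Moreover, $q(v_t)$ and $p(v'_t)$ are $o(\del)$ along this orbit for $t\in[j-T,j'-T]$. So for large $M$ the walk stays in $X(\del)$ on $[j-T,j'-T]$. It even stays in $\cC$, since $\lam_1(x_{j-T})\geq e^{-2T}$ and $l\leq\del^{-2d}$. Hence $v'$ is $j'$-good, unless $H(x_{j'-T},v')>\del^{-1}$.

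We bound the contribution of these exceptions. Every nonzero term has $\|v'_j\|\ll\del\ll\|(v'_j)_*\|$. By Proposition \ref{Prop_count}, the expected number of such $v'$ of the relevant types is $O(\del^d)$. Fix one of them and condition on the walk up to time $j$. We have $H(x_j,v')\leq e^{CT}$, and we may restrict to the event that $\|v'_t\|\leq C\del$ on $[j,j']$.

Given the walk up to time $j'-T$, the expectation of $\Phi(v'_{j'}/\del)$ is $O(e^{-T}f(v'_{j'-T}))$ by \eqref{Eq_vector}. It vanishes unless $\|v'_{j'-T}\|\geq e^{-2T}$, and then $f\ll g$. Now apply Lemma \ref{Lem_quotient} with $\sigma=1$, together with \eqref{Eq_vector}. Since $\gamma l\geq L^5$, the exceptions contribute $\lesssim\del^{d+1}e^{-l}$ to $\bE Z$. So \eqref{Eq_Z} remains true when only $j'$-good $v'$ are counted.

Finally, a given $v'$ occurs for at most one $l$, because $0<\tau(q(v'_{j'})/\del)+l<1$. It occurs for at most two $v$, and has one type for each. Summing \eqref{Eq_Z} gives \eqref{Eq_renewal}.
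\end{proof}

\section{Upper bound for the probability of staying in the cusp}\label{Sec5}
In this section, we assume the hypotheses of Theorem \ref{Thm_main}(2). Then \eqref{Eq_standing} holds in both directions of time, and we choose the direction with $d_+\leq d_-$. We take $m=d_+$, except that $m=2$ if $d_+=1$ and $w_2=0$. Thus $n\geq3$, and $m=1$ only if $w_2<0$.

\begin{prop}\label{Prop_upper}
Let $c>c(a)$. If $M$ is large and $\del$ is then small enough, then for every $x_0$,
\[
\sum_te^{(1-c\del^d)t}\,\bP(x_s\in X(\del)\text{ for all }s\leq t)<\infty.
\]
\end{prop}

Put $\eta=c\del^d$. Call $t$ \textit{alive} if $x_s\in X(\del)$ for all $s\leq t$. For an adapted process $F_t\geq0$, write
\[
\Sigma[F]=\sum_{t\leq J}e^{(1-\eta)t}\,\bE[F_t;\ t\text{ alive}].
\]
Further conditions are written after a semicolon. When no vector is specified, $f,g,H$ are evaluated at a shortest vector of $x_t$. Let $S=\Sigma[g]$.

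If the proposition fails, then $S\to\infty$ as $J\to\infty$. We assume this and seek a contradiction. We treat time $0$ as lying on every wall. Its contributions to the sums below are bounded independently of $J$, and we take $J$ so large that they are at most $e^{-L^2}S$. They are then absorbed by the terms containing $S$, and we omit them.

Put $\ell_k=\sum_{i\leq k}\log(\del/\lam_i)$. This sequence is concave in $k$, with $\ell_0=0$ and $\ell_d=-dL+O(1)$. At alive times $\ell_1\geq0$. On wall $k$ we have $2\ell_k=\ell_{k-1}+\ell_{k+1}+O(1)$. The definition of $H$ gives
\begin{equation}\label{Eq_H}
\log H\geq\ell_k-\frac{d-k}{d-1}\ell_1+\frac{d(k-1)}{d-1}L-O(1).
\end{equation}

A time on wall $1$ is called a \textit{birth}. A time $t$ is \textit{old} if the last birth $t_1\leq t$ satisfies $t-t_1\geq L^7(1+\ell_1(x_{t_1}))$. On $[t_1,t]$ the shortest vector $v$ does not change. So $\|q(v)\|\leq e^{-L^5}$ at old alive times. Put $B=\Sigma[(1+\ell_1)f;\text{birth}]$. For fixed $0<\sigma<d-1$,
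\begin{equation}\label{Eq_old}
\Sigma[g;\text{not old}]\lesssim B,\qquad\Sigma[gH^\sigma;\text{old}]\lesssim S.
\end{equation}
To see this, condition on the last birth. The first bound follows from \eqref{Eq_vector}, and remains true if the threshold for being old is increased by $O(T)$. The second follows from Lemma \ref{Lem_quotient}, applied to the events of being alive with no further birth. Here we use that $\log H\ll L+\ell_1$ at a birth.

\subsection{Subspaces of higher dimension}
For $1\leq k\leq d-1$, let
\[
\omega_k=\min\left(\frac{1+(1-\gamma_0)(k-1)}m,\ \frac{1+(1-\gamma_0)(d-k-1)}n\right).
\]
Here $\gamma_0$ is a small positive constant if $m\geq2$, and $\gamma_0=0$ if $m=1$. The sequence $\omega_k$ is concave, and
\[
\omega_1=\frac1m,\quad\omega_{d-1}=\frac1n,\quad\omega_2<\frac2m,\quad\frac{d-k}{d-1}\,\omega_1\leq\omega_k\leq1.
\]

\begin{lem}\label{Lem_strict}
For $2\leq k\leq d-2$ we have $\chi(\be_k/\omega_k)>1$.
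\end{lem}
\begin{proof}
Let $s=1/\omega_k$, so that $\nu=(1+s,\dots,k+s,k+1,\dots,d)$. The gaps of $\nu^\uparrow$ are at most $1$. So $e_j$ is nonincreasing, and $\sum_je_j=ks$.

If $k<m$, then $m/k<s<m+1-k$. Hence $e_j=0$ for $j>m$, and Chebyshev's sum inequality gives $\chi\geq ks/m>1$.

If $k=m$, then $s$ is slightly larger than $1$ and $e=(s,\dots,s,1,s-1,0,\dots,0)$. Hence
\[
\chi=1+(s-1)(1-w_m+w_{m+1})\geq1+(s-1)(1-\tfrac1m-\tfrac1n)>1.
\]

If $k>m$, then $n/(d-k)\leq s<k+1-m$, so $e_j=s$ for $j\leq m$. Chebyshev's inequality for the indices $j>m$ gives $\chi\geq s(d-k)/n$. This exceeds $1$ if $m\geq2$. If $m=1$ it equals $1$, but then Chebyshev's inequality is strict. Indeed $w_2>w_d$, and $e_2=\min(s,k-1)$ exceeds the mean $(k-1)s/n$ of $e_2,\dots,e_d$.
\end{proof}

Fix $\theta>0$ small in terms of $d$, and let $\eps=\theta/(20d)$ and $\sigma=(1-\eps)(d-1)$. Put $\beta_1=0$, $\beta_2=\eps$ and $\beta_k=\theta(k-2)^2$ for $k\geq3$. Define
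\[
G_k=\exp\frac{(1-\gamma)(\ell_k+\beta_kL)}{\omega_k},\quad G=\max_{1\leq k<d}G_k,\quad Q_k=\Sigma[G_k;G_k\geq G_1],\quad Q=\sum_{k=2}^{d-1}Q_k.
\]
At alive times $G\geq G_1=g\geq1$. The second differences of $\beta_k$ are at least $\theta/2$. So the concavity of $\omega_k$ gives
\begin{equation}\label{Eq_wall}
G_k\ll\del^{\theta/5}G\qquad\text{on wall }k,\quad2\leq k\leq d-2.
\end{equation}
Since $\omega_2<2/m$, at a birth we have $G_2\gg\del^{-\eps/2}e^{\kappa\ell_1}f$. Hence
\begin{equation}\label{Eq_B}
B\ll\del^{\eps/2}Q.
\end{equation}
We will also use the following consequence of \eqref{Eq_old} and \eqref{Eq_B}:
\begin{equation}\label{Eq_split}
\Sigma[\min(G,\del^{\alpha}gH^\sigma)]\lesssim Q+\del^\alpha S\qquad(\alpha\geq0).
\end{equation}

A hyperplane stays short with the same exponential rate as a vector, so hyperplanes need a separate argument.

\begin{lem}\label{Lem_hyper}
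We have $Q_{d-1}\lesssim\del^\kappa(Q+\del^dS)$.
\end{lem}
\begin{proof}
Put $Z=\Sigma[e^{n\ell_{d-2}/2}]$. On wall $d-1$ we have $e^{n\ell_{d-1}}\asymp\del^{nd/2}e^{n\ell_{d-2}/2}$. Condition on the last visit to this wall and use \eqref{Eq_vector} for hyperplanes. This gives
\[
Q_{d-1}\lesssim\eta^{-1}\del^{nd/2-n\beta_{d-1}}Z.
\]

Suppose first that $m\geq2$. Then $e^{n\ell_{d-2}/2}\leq G$, because $\omega_{d-2}<2/n$. By \eqref{Eq_H}, we also have $e^{n\ell_{d-2}/2}\ll\del^\alpha gH^\sigma$, where $\alpha=\frac{nd(d-3)}{2(d-1)}\geq\frac{3d}4$. As $nd/2-d\geq d/2$, the bound \eqref{Eq_split} proves the lemma with $\kappa=d/4-n\beta_{d-1}$.

Now let $m=1$, so that $n=d-1$ and $w_2<0$. Call a subspace \textit{steep} if it lies in the cone $\{\|p\|\leq\|q\|\}$. A vector outside this cone stays outside it. Hence a subspace which is steep at some time was steep at all earlier times.

If a hyperplane $V$ is not steep, then the last $n$ coordinates of its normal vector have norm $\gg|V|$. So $|V_t|\gg e^{|w_2|t}|V|$. Keeping the factors with $i\geq3$ in Lemma \ref{Lem_moment}, and summing over the $t$ with $e^{|w_2|t}\ll\rho/|V|$, we get
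\[
\sum_te^t\,\bP(|V_t|\leq\rho)\ll(\rho/|V|)^n.
\]
Thus the factor $\eta^{-1}$ is needed only for steep hyperplanes:
\begin{equation}\label{Eq_steep}
Q_{d-1}\lesssim\del^{nd/2-n\beta_{d-1}}(Z+\eta^{-1}Z'),\qquad Z'=\Sigma[e^{n\ell_{d-2}/2};V_{d-2}\text{ steep}].
\end{equation}

For $0\leq i\leq d-3$ and $j\in\{d-1,d\}$, let $\ell^{ij}$ be the value at $d-2$ of the chord joining $(i,\ell_i)$ and $(j,\ell_j)$. Put $Z_{ij}=\Sigma[e^{n\ell^{ij}/2}]\leq Z$. Define $Z'_{ij}$ in the same way, with the extra condition that $V_i$ is steep.

Since $\omega_k=(d-k)/n$, for $i\geq1$ the function $n\ell^{ij}/2$ is, up to a constant, a convex combination of $\ell_i/\omega_i$ and $\ell_{d-1}/\omega_{d-1}$. The first coefficient is positive, and so is the second if $j=d-1$. For $i\geq2$, its exponents satisfy $\chi>1$ by Lemma \ref{Lem_strict} and concavity. The same is true for $(i,j)=(1,d-1)$. Indeed, a rearrangement which is minimizing for both $(2,2,3,\dots,d)$ and $(1,2,\dots,d-1,1)$ would have $w_d=w'_d\geq w_2$.

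The difference $\ell_{d-2}-\ell^{ij}$ is a combination, with positive coefficients, of the numbers $2\ell_k-\ell_{k-1}-\ell_{k+1}\geq0$ for $i<k<j$. So there is $\vartheta=\vartheta(d)\in(0,1)$ such that
\[
\ell^{ij}\leq\vartheta\ell^{i-1,j}+(1-\vartheta)\ell_{d-2}+O(1)\qquad\text{on wall }i.
\]
On wall $j=d-1$ the same holds with $\ell^{i,d}$ in place of $\ell^{i-1,j}$.

Lemma \ref{Lem_restart} gives $Z\ll Z_{d-3,d-1}$. Combined with H\"older's inequality, it also gives
\[
\frac{Z_{i,d-1}}Z\ll\Big(\frac{Z_{i-1,d-1}+Z_{i,d}}Z\Big)^\vartheta\quad(i\geq1),\qquad\frac{Z_{i,d}}Z\ll\Big(\frac{Z_{i-1,d}}Z\Big)^\vartheta\quad(i\geq2).
\]
Steepness passes to earlier times and to subspaces. So $Z'\ll Z'_{d-3,d-1}$, and the last two inequalities also hold with primes in all numerators. Iterating, we find with $\vartheta'=\vartheta^d$ that
\begin{equation}\label{Eq_iter}
Z\ll Z_{1,d}+Z_{0,d-1},\qquad Z'\ll(Z'_{1,d}+Z_{0,d-1})^{\vartheta'}Z^{1-\vartheta'}.
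\end{equation}

We estimate the three terms. The function $e^{n\ell^{0,d-1}/2}=e^{(d-2)\ell_{d-1}/2}$ is at most $G$, and it is $\ll\del^dgH^\sigma$ by \eqref{Eq_H}. So $Z_{0,d-1}\lesssim Q+\del^dS$.

Next, $e^{n\ell^{1,d}/2}\asymp\del^{d(d-3)/2}f\leq\del^df$. The norm $\|v_t\|$ ranges over $O(1+t)$ dyadic scales, so \eqref{Eq_vector} gives $\bE f(v_t)\ll(1+t)e^{-t}f(v)$. If $v_t$ is steep, then $\|v_t\|\ll e^{w_2t}\|v\|$. The factors $i=1,2$ in Lemma \ref{Lem_moment} then give $\bE[f(v_t);v_t\text{ steep}]\ll e^{-t}f(v)$. Conditioning on the last birth, we obtain
\[
Z_{1,d}\ll\del^d\eta^{-2}B\ll\del^{-d}Q,\qquad Z'_{1,d}\ll\del^d\eta^{-1}B\ll Q.
\]
Since $nd/2\geq2d$, the bounds \eqref{Eq_steep} and \eqref{Eq_iter} prove the lemma with $\kappa=d\vartheta'-n\beta_{d-1}$. This is positive for small $\theta$.
\end{proof}

\begin{lem}\label{Lem_Q}
We have $B\ll Q\lesssim\del^{d-2d\eps}S$.
\end{lem}
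\begin{proof}
Let $2\leq k\leq d-2$. By Lemma \ref{Lem_strict}, we may apply Lemma \ref{Lem_restart} to $G_k$ and the events of being alive with $G_k\geq G_1$. At a restart, either we are on wall $k$, or this inequality failed one step earlier. In the second case $G_k\ll g$. So \eqref{Eq_wall} gives
\[
Q_k\ll\del^{\theta/5}Q+\Sigma[g;G_k\geq G_1].
\]
If $G_k\geq G_1$, then $\ell_k\geq\frac{d-k}{d-1}\ell_1-\beta_kL$. By \eqref{Eq_H}, this implies $H^\sigma\gg\del^{-d+2d\eps}$. Hence the last sum is $\lesssim B+\del^{d-2d\eps}S$ by \eqref{Eq_old}. Sum over $k$, and use \eqref{Eq_B} and Lemma \ref{Lem_hyper}. We get $Q\lesssim\del^\kappa Q+\del^{d-2d\eps}S$, and the lemma follows because $Q$ is finite.
\end{proof}

\subsection{Regular births}
Call a time $t$, with shortest vector $v$, \textit{ripe} if the following hold:
\begin{enumerate}
\item[(R1)] all times in $[t-2T,t]$ are old;
\item[(R2)] $H\leq e^{L^2}$ throughout $[t-2T,t]$;
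\item[(R3)] no $y\in x_t\smallsetminus\bZ v_t$ has $\|y\|\leq e^{2L^2}$ and $\|y_*\|\leq e^{-L^3}$.
\end{enumerate}
Let $t_1$ be a birth, and let $t_2\leq t_1$ be the last time on wall $2$. Call $t_1$ \textit{regular} if $\ell_1(x_{t_1})\leq L^2$, $t_1-t_2\leq L^2$, and $t_2$ is ripe.

\begin{lem}\label{Lem_irregular}
We have $\Sigma[f;\text{irregular birth}]\lesssim\del^{d+\theta/10}S$.
\end{lem}
\begin{proof}
We first show that
\begin{equation}\label{Eq_unripe}
\Sigma[g;\text{not ripe},\ \ell_1\leq3L^2]\lesssim B+\del^dS.
\end{equation}
The times which fail (R1) contribute $\lesssim B$. At the other times $t$ we have $f\ll g$ throughout $[t-2T,t]$, since $\ell_1\ll T$ there. If (R2) fails at a time $s$, condition on $s$ and use \eqref{Eq_vector}. These times contribute $\lesssim\Sigma[g;\text{old},H>e^{L^2}]\lesssim e^{-L^2}S$.

Suppose that only (R3) fails, and let $V$ be the plane spanned by $v$ and $y$. At time $t-T$ we have $|V|/|v|\ll R'$, where $R'=e^{|w_d|T-L^3}$. At time $t$,
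\[
g\leq e^{CL^2}|v|^{-m-1}(|V|/|v|)^{2-d}.
\]
These exponents give $\nu=(m+2,d,3,\dots,d)$, and hence $\chi=1+|w_d|$. By \eqref{Eq_crude}, at time $t-T$ the sum of $(|V|/|v|)^{2-d}$ over all possible planes is $\ll H^{d-1}|v|R'$. So Lemma \ref{Lem_moment}, applied from time $t-T$, bounds the contribution of these times by $e^{CL^2-L^3}S$. This proves \eqref{Eq_unripe}.

At a birth $f\ll e^{-\kappa\ell_1}G_2$, so the births with $\ell_1>L^2$ contribute $\ll e^{-\kappa L^2}Q$. For the other births, bound $f$ by $G_2$ and condition on $t_2$. By Lemmas \ref{Lem_moment} and \ref{Lem_strict} and by \eqref{Eq_wall}, the conditional expectation of $e^{t_1-t_2}G_2(x_{t_1})$ is
\[
\ll e^{-\kappa(t_1-t_2)}\del^{\theta/5}G(x_{t_2}).
\]
Hence the births with $t_1-t_2>L^2$ contribute $\ll e^{-\kappa L^2}(S+Q)$. For the remaining irregular births, $t_2$ is not ripe and $\ell_1(x_{t_2})\leq3L^2$. By \eqref{Eq_unripe}, they contribute $\lesssim\del^{\theta/5}(Q+B+\del^dS)$. Now apply Lemma \ref{Lem_Q}, recalling that $2d\eps=\theta/10$.
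\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop_upper}]
\textit{Step 1: a weight function.}
Fix $\Lam$ with $\varrho(a)<\Lam<2\zeta(d-1)c$. Let $\del'=e^{3/M}\del$ and $I=[-1/M,1+1/M]$. Put
\[
g_0(y)=\|y\|^{-(1-\gamma)m}\one_{\{\|y\|\leq1\}},\quad\bar g(z)=\int g_0(p,z,0)\,dp,\quad\psi=\sum_{i\geq0}\Lam^{-i-1}K^i\bar g.
\]
We have $\|\bar g\|_1\lesssim1$ because $m\leq d-d_-$. As $K$ is bounded, $\|\psi\|_1\lesssim1$. Also $K\psi+\bar g=\Lam\psi$. Define
\[
\Phi_0(v)=\int_{\tau(q')\in I}W(v,v')\psi(z')\,dv',\quad\Phi=\Phi_0+g_0,\quad\Phi^+(p,z,q)=\Phi(p,z,0),
\]
where $v'=(0,z',q')$. Then $\Phi\leq\Phi^+$. By the invariance of $W\,dp\,dq'$,
\begin{equation}\label{Eq_super}
\int\Phi^+(p,z)\,dp\leq(1+2/M)\Lam\psi(z).
\end{equation}

Say that a vector is \textit{established} by time $s$ if it is the shortest vector at some old alive time not exceeding $\min(s,J)$. Counting vectors up to sign, put
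\[
S^*=\sum_{j\in\bZ}e^{(1-\eta)j}\,\bE\sum_{v\text{ established by }j-T}\Phi(\hat v_j/\del').
\]
If $t\leq J$ is alive and all of $[t-T-1,t]$ is old, then $g(v_t)\ll g_0(\hat v_{\lfloor t\rfloor}/\del')$. The other times contribute $\lesssim B$ to $S$, which is $o(S)$ by Lemma \ref{Lem_Q}. Hence $S\ll S^*$. We will show that $S^*$ is finite and smaller than itself.

Attach to each established vector the last birth before the time at which it is first established. Split $S^*=S^*_{\rm reg}+S^*_{\rm irr}$ according to whether this birth is regular.

\textit{Step 2: irregular births.}
By Lemma \ref{Lem_bridge},
\[
\Phi_0(p,z)\lesssim\sum_NN^{1-d}\one_{\{\|(p,z)\|\leq CN\}}.
\]
If $v$ is the shortest vector at an alive birth $t_1$, then $\|q(\hat v_j)\|\ll\del$ for $j\geq t_1$. Since $\sum_NN^{1-d+m}<\infty$, the bounds \eqref{Eq_vector} show that the conditional expectation of $\Phi(\hat v_j/\del')$ is $\lesssim e^{t_1-j}f(v_{t_1})$. Therefore $S^*$ is finite. By Lemma \ref{Lem_irregular},
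\[
S^*_{\rm irr}\lesssim\eta^{-1}\del^{d+\theta/10}S\ll\del^{\theta/10}S^*.
\]

\textit{Step 3: regular births produce bridges.}
Let $v'$ be attached to a regular birth $t_1$, and let $v$ be the shortest vector at time $t_2$. Since $v$ is already established by then, $v'\neq\pm v$. The plane $V_2$ does not change on $[t_2,t_1]$. So it is spanned by $v$ and $v'$, and it contains the shortest vector at all these times. On $[t_2,t_1]$, the lengths of $v,v'$ and the covolume of $V_2$ lie between $e^{-CL^2}$ and $e^{CL^2}$. Hence $v'$ has a type $r/N$ with $N\leq e^{CL^2}$, and these shortest vectors have the form $(iv+i'v')/N$ with $|i|,|i'|\leq e^{CL^2}$.

Let $j$ be the integer with $\tau(q(\hat v'_j)/\del')\in[0,1)$. Then $j\leq t_1$. By (R3), we have $j\geq t_2-CL^3$ and $\|(\hat v'_j)_*\|\geq e^{-T_1}$. By (R1) and (R2), the time $j-T$ is old, its shortest vector is $v$, and $(x_{j-T},v_{j-T})$ is prepared. Moreover $\|p(\hat v'_j)\|\leq e^{-L^5}$, since $v'$ is still short at time $t_1+L^7$.

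Along the true orbit, the lattice in $V_2$ has $\lam_1\leq e^{2/M}\del$ for all real $t\in[t_2,t_1]$. Now change $\hat v_j$ and $\hat v_j'$ by at most $e^{-2T_1}$. Then delete the $E_-$-component of the first and the $E_+$-component of the second. Since $|t-j|\ll L^3$, we still have $\lam_1\leq\del'$ on $[t_2,t_1]$. The first vector now has norm at most $\del'$ for all $t\leq t_2$, and the second for all $t\geq t_1$. So after division by $\del'$, the lattice $\Del_{r/N}$ of the modified pair is a bridge.

\textit{Step 4: counting.}
Fix $j$. Condition on the walk up to time $j-T\leq J$, and suppose that this time is alive and old, and is prepared with its shortest vector $v$. Condition also on all later steps except $b=b_{j-T}$. Then $\hat x_j=a_Tubx_{j-T}$ with $u$ fixed.

Let $b'$ be any possible value of $b$, and put $v^\circ=a_Tub'v_{j-T}$. Let $\mathcal A_{r/N}$ be the set of $y$ such that $\tau(q(y)/\del')\in I$ and $\Del_{r/N}(v^\circ/\del',y/\del')$ is a bridge, after the two components are deleted. Put
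\[
F'(y)=\one_{\mathcal A_{r/N}}(y)\sum_{l\geq0}e^{(1-\eta)l}\Phi^+(a_ly/\del').
\]
On $\{\|y\|\leq e^{T_1},\ \|y_*\|\geq e^{-T_1}\}$, let $F(y)$ be the infimum of $F'(y+\xi)$ over $\xi\in E_*$ with $\|\xi\|\leq e^{-2T_1}$. Let $F=0$ elsewhere.

By Step 3 and \eqref{Eq_fixed}, a vector $v'$ of type $r/N$ which is attached to a regular birth and has this value of $j$ contributes at most $e^{(1-\eta)j}F(\hat v'_j)$ to $S^*_{\rm reg}$. This holds for both signs of $v'$. By \eqref{Eq_super},
\[
\sum_{r/N}N^{-d}\int F'\leq\frac{(1+2/M)\Lam\,\del'^{\,d}}{1-e^{-\eta}}\,\Phi_0(v^\circ/\del').
\]
Apply Proposition \ref{Prop_count}, and divide by $2$ for the sign of $v'$. Then average over $b'$ with the law of $b$, so that $v^\circ$ has the law of $\hat v_j$. Since $v$ is established by time $j-T$, summing over $j$ gives
\[
S^*_{\rm reg}\leq(1+o(1))\frac{(1+2/M)e^{3d/M}\Lam}{2\zeta(d-1)c}\,S^*.
\]
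For large $M$ the fraction is less than $1$. Together with Step 2, this contradicts $0<S^*<\infty$.
\end{proof}

\section{Proofs of Theorem \ref{Thm_main} and Corollary \ref{Cor_main}}\label{Sec6}
We give $X$ the metric induced by a right invariant metric on $\SL_d(\bR)$. Let $m_U$ be the Haar measure of $U$. For a fixed bounded neighbourhood $O\subset U$ of the identity, $m_U(a_{-t}Oa_t)\asymp e^{-\hm t}$.

\begin{proof}[Proof of Theorem \ref{Thm_main}]
(1) Let $0<c<c(a)$ and $h=\hm-1+c\del^d$. Take $\cC$ and $x_0$ from Proposition \ref{Prop_lower}. While the walk stays in $\cC$, the true orbit stays in a compact set $\cC'\subset X(e^{2/M}\del)$. The law of $u_{0,\infty}$ has bounded density and bounded support. So, along a sequence of integers $t\to\infty$, the $u$ in this support with $a_sux_0\in\cC'$ for all $s\in[0,t]$ form a set of measure at least $e^{(h-\hm-o(1))t}$.

For a small fixed $\eps>0$, the corresponding points $ux_0$ therefore contain a $(t,\eps)$-separated set of size at least $e^{(h-o(1))t}$. By Misiurewicz's argument, as in \cite[proof of Proposition 3.1]{Kim24}, a weak$^*$ limit of the empirical measures of these sets is an $a$-invariant probability measure of entropy at least $h$. It is carried by points whose forward flow orbit stays in $\cC'$.

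Averaging over $a_s$, $0\leq s\leq1$, preserves entropy. Some ergodic component of the resulting flow invariant measure on $\cC'$ has entropy at least $h$. Letting $c\to c(a)$ and $M\to\infty$ slowly as $\del\to0$ proves (1).

(2) The lower bound follows from (1). Let $c>c(a)$, and let $Y$ be the closed invariant set of points whose whole orbit lies in $X(e^{-3/M}\del)$. For a homeomorphism of a locally compact metric space, the entropy of every invariant probability measure is at most Bowen's entropy, which is defined by spanning sets of compact subsets \cite{HK95}. So it suffices to bound Bowen's entropy of $a$ on $Y$.

The density of $u_{0,\infty}$ is bounded below on a neighbourhood of the closure of some open set $O_1\subset U$. A compact subset of $Y$ is covered by finitely many sets $O_PO_1x_0$. Here $O_P$ is an arbitrarily small neighbourhood of the identity in the parabolic subgroup opposite to $U$. If $yux_0\in Y$ with $y\in O_P$ and $u\in O_1$, then the forward orbits of $yux_0$ and $ux_0$ stay close.

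Let $O\subset U$ be small, and take a maximal family of such $u$ for which the sets $a_{-t}Oa_tu$ are disjoint. These points give a spanning set up to time $t$, at a scale that tends to $0$ with $O$ and $O_P$. If $u_{0,\infty}$ lies in one of the sets $a_{-t}Oa_tu$, then the walk from $x_0$ stays in $X(\del)$ up to time $t$. By Proposition \ref{Prop_upper}, the family has $O(e^{(\hm-1+c\del^d)t})$ members, with a constant independent of $t$. Hence
\[
h(e^{-3/M}\del)\leq\hm-1+c\del^d.
\]
Let $\del\to0$, then $M\to\infty$, and then $c\to c(a)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor_main}]
Reversing time if necessary, assume that $d_+=m\leq n=d_-$. By Lemma \ref{Lem_bridge}, the upper bound in \eqref{Eq_K} is attained term by term. So
\[
\varrho(a)=2^{m+n}\sum_{N\geq1}\varphi(N)N^{-D}.
\]
For $D\geq3$ the series equals $\zeta(D-1)/\zeta(D)$, and Theorem \ref{Thm_main}(2) applies. For $D=2$ it diverges, and Theorem \ref{Thm_main}(1) gives the last assertion.
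\end{proof}

\end{document}
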